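\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\hn}{\widehat{\nabla}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Small ADM Mass and the Linearized Einstein Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the first order term in the stability of the three dimensional Positive Mass Theorem. Outside a set with boundary area $O(m^2)$, an asymptotically flat manifold with nonnegative scalar curvature and mass $m$ has coordinates in which $g=\delta+h+O(m)$, where $h$ is transverse traceless and has linearized energy at most $m$. We then show that a maximally foliated spacetime obeying the dominant and strong energy conditions is, off a set of small volume, Minkowski space plus a solution of the linearized vacuum equations, up to an error $o(\sqrt m)$. No symmetry, curvature bound, or uniform falloff is assumed.
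\end{abstract}
\maketitle

\section{Introduction}

A weak gravitational field is expected to consist of a linear wave together with smaller corrections. We ask whether small total mass is enough to make a field weak in this sense. Throughout, $(M,g)$ is a smooth, complete, connected, orientable $3$-manifold without boundary. It is asymptotically flat if its scalar curvature $R$ is integrable and it has finitely many ends, each with coordinates in which $\partial^j(g-\delta)=O(r^{-\tau-j})$ for $j\le2$ and some $\tau>\frac12$. The ADM mass of an end is
\[
m=\lim_{r\to\infty}\frac1{16\pi}\int_{S_r}(g_{ij,j}-g_{jj,i})\nu^i .
\]
By the Positive Mass Theorem of Schoen-Yau \cite{SY} and Witten \cite{W}, if $R\ge0$, then $m>0$ unless $M$ is Euclidean space. We assume $m>0$ from now on.

Stability of this theorem was established in rotational symmetry by Lee-Sormani \cite{LS} and LeFloch-Sormani \cite{LeS}, and for spherically symmetric initial data sets by Bryden-Khuri-Sormani \cite{BKS}. Our starting point is the work of Bryden \cite{B}, who proved $W^{1,p}$ stability, $p<2$, away from the axis for a class of axisymmetric manifolds. Without symmetry, Bray-Finster \cite{BF} used the Witten spinor to bound curvature, and Kazaras-Khuri-Lee \cite{KKL} proved stability under a lower Ricci bound. Dong-Song \cite{DS} then proved the Huisken-Ilmanen conjecture: as $m\to0$, the manifolds converge to $\R^3$ once sets of small boundary area are removed. Wang-Zhang \cite{WZ} have extended this to all dimensions. See \cite{S} for a survey.

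These results show that the deviation from flat space tends to zero. We will determine its leading term, and show how that term evolves in time.

\begin{definition}
A symmetric tensor $h$ on $\R^3$ is transverse traceless (TT) if $h_{aa}=0$ and $\partial_ah_{ab}=0$. A linear wave is a family of TT tensors $h(t)\in\dot H^1(\R^3)$ with $\partial_t^2h=\Delta h$ and finite energy
\[
\mathcal E(h)=\frac1{64\pi}\int_{\R^3}|\nabla h|^2+|\partial_th|^2 .
\]
\end{definition}

Linear waves solve the vacuum Einstein equations linearized at the Minkowski metric $\eta$. Their energy is the quadratic term in the expansion of the mass about flat space \cite{BD,CM}. That expansion presupposes closeness to flat space in a strong norm, which small mass does not provide. Our first theorem needs no such hypothesis. We write $L^{p,\infty}$ for weak $L^p$.

\begin{theorem}\label{static}
There is a universal constant $C$ with the following property. Let $(M,g)$ be asymptotically flat with $R\ge0$, and choose an end, of mass $m$. Then a neighborhood of infinity in that end is identified by harmonic coordinates with a smooth domain $\Omega\subset\R^3$ such that
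\begin{equation}\label{domain}
|\partial\Omega|\le Cm^2,\qquad|\R^3\setminus\Omega|\le Cm^3,\qquad|g-\delta|\le\tfrac1{10}\ \text{ on }\Omega,
\end{equation}
and there is a TT tensor $h\in\dot H^1(\R^3)$ such that
\begin{equation}\label{energy}
\frac1{64\pi}\int_{\R^3}|\nabla h|^2\le m
\end{equation}
and
\begin{equation}\label{remainder}
\|g-\delta-h\|_{L^{3,\infty}(\Omega)}+\|\partial(g-\delta-h)\|_{L^{3/2,\infty}(\Omega)}\le Cm .
\end{equation}
\end{theorem}

A domain satisfying \eqref{domain} was found by Dong-Song \cite{DS}; the new content is \eqref{energy} and \eqref{remainder}. The tensor $h$ is of order at most $\sqrt m$, while the remainder obeys the same bounds as the Newtonian potential $m/r$.

Our main theorem concerns spacetimes.

\begin{definition}\label{adm}
Let $\g=-N^2dt^2+g_t$ be a smooth Lorentzian metric on $M\times[0,T]$, where $M$ has one end and $N>0$. Put $n=N^{-1}\partial_t$ and $k=(2N)^{-1}\partial_tg_t$. We call $\g$ admissible if
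\begin{enumerate}
\item each $g_t$ is asymptotically flat, with $\partial^j(N-1)=O(r^{-\tau-j})$ and $\partial^jk=O(r^{-1-\tau-j})$ for $j\le1$, all in one chart and uniformly in $t$;
\item the slices are maximal, that is, $\tr k=0$;
\item $\g$ satisfies the dominant energy condition, and $\mathbf{Ric}(n,n)\ge0$.
\end{enumerate}
\end{definition}

Condition (3) holds in vacuum, and its second half follows from the strong energy condition. By (1), all slices have the same mass $m$. The falloff constants are arbitrary and enter none of our estimates. The topology of $M$ is also arbitrary, and black holes may be present or may form.

\begin{theorem}\label{dynamic}
Let $\g$ be admissible with mass $m$. Apply Theorem \ref{static} to $g_0$, and use the resulting coordinates on $\Omega\times[0,T]$. There are a linear wave $h$, determined by the initial data, and a decreasing family of sets $\Omega_t\subset\Omega$, with
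\[
\mathcal E(h)\le m,\qquad|\R^3\setminus\Omega_t|\le C(m^3+mt^2),
\]
such that for all $t\in[0,T]$, $L\ge\max\{m,t\}$, and $x_0\in\R^3$,
\begin{equation}\label{strong}
\frac1{L^3}\int_{\Omega_t\cap B(x_0,L)}|\g-\eta-h|(t,x)\,dx\le C\left(\frac mL\right)^{3/5}.
\end{equation}
Moreover, for each $\gamma\in(\frac12,1)$ and $f\in C_c^\infty(B(0,1))$,
\begin{equation}\label{weak}
\frac1{L^3}\left|\int_{\Omega_t}(\g-\eta-h)(t,x)\,f\!\left(\frac{x-x_0}L\right)dx\right|\le C_\gamma\left(\frac mL\right)^{\gamma}\|f\|_{H^3}.
\end{equation}
The constant $C$ is universal, and $C_\gamma$ depends only on $\gamma$.
\end{theorem}

A wave of energy $m$ and extent $L$ can have amplitude of order $(m/L)^{1/2}$, so both errors are of higher order. The bound \eqref{weak} comes arbitrarily close to the size $m/L$ of the Newtonian correction. We do not claim that the exponent $\frac35$ is optimal.

\begin{cor}\label{limit}
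Let $\g_i$ be admissible metrics on $M_i\times[0,T]$ with $m_i\to0$. After passing to a subsequence, there is a linear wave $h_\infty$ with $\mathcal E(h_\infty)\le1$ such that, for every $t\in[0,T]$,
\[
m_i^{-1/2}\,1_{\Omega_{i,t}}(\g_i-\eta)(t)\to h_\infty(t)\quad\text{in }L^1_{loc}(\R^3).
\]
If $\mathcal E(h_\infty)=1$, then also $m_i^{-1/2}\,1_{\Omega_{i,t}}k_i(t)\to\frac12\partial_th_\infty(t)$ in $L^2(\R^3)$ for every $t$.
\end{cor}

The stability theorems for Minkowski space \cite{CK,LR} and the bounded $L^2$ curvature theorem \cite{KRS} require control of at least two derivatives of the metric. Those theorems also construct the spacetime, whereas we assume that the maximal foliation exists. Our conclusion is that, for as long as it does exist, the mass alone justifies the linear approximation, although it controls only one derivative, and that only on part of each slice.

Let us describe the proof. In \cite{B}, Brill's mass formula bounds the gradient of one metric function in $L^2$ and the Laplacian of another in $L^1$. We find a similar splitting without symmetry by comparing the harmonic coordinates of \cite{BKKS} with the frame defined by the Witten spinor $\psi$; for this frame see \cite{F}. For the dynamics we use the known fact that in vacuum the derivative of $\psi$ is a Rarita-Schwinger field; see Mason-Nicolas \cite{MN}, who proposed such fields as a tool for the global analysis of the Einstein equations. The main difficulty is that the region on which we have no control moves with time. We therefore never differentiate a chart or a cutoff in $t$. Instead we build test fields from the resolvent of the Dirac operator, and prove by a weighted Hardy inequality that this resolvent is almost independent of time.

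\section{Background Information}

From here on, the constants in $\lesssim$ and $O(\cdot)$ are universal, except that they may depend on the exponent $\alpha$ introduced in Section \ref{sec4}. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and real inner product, on $M$ or on $\R^3$. Repeated indices are summed.

\subsection{The Witten spinor}
Identify $\R^3$ with the imaginary quaternions, with basis $\ii_1,\ii_2,\ii_3$. The spinor bundle $S$ has fiber $\HH$, on which $Spin(3)$ and tangent vectors act by left multiplication. Right multiplication by $\HH$ is parallel and commutes with the Dirac operator $D$.

Suppose $R\ge0$. By \cite{W,PT,Ba}, the map $D:\dot H^1\to L^2$ is an isomorphism, and there is a spinor $\psi$ with $D\psi=0$ which tends to $1$ in the chosen end and to $0$ in the others. It satisfies
\begin{equation}\label{witten}
\int_M|\nabla\psi|^2+\tfrac14R|\psi|^2=4\pi m .
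\end{equation}
Put $w=1-|\psi|^2$. The formula $D^2=\nabla^*\nabla+\frac14R$ and the maximum principle give
\begin{equation}\label{w}
-\Delta w=2|\nabla\psi|^2+\tfrac12R|\psi|^2,\qquad0<w\le1 .
\end{equation}

Where $\psi\ne0$, the equations $E_a\cdot\psi=\psi\,\ii_a$ define an orthonormal frame, asymptotic to the coordinate frame. The fields $X_a=|\psi|^2E_a$ are quadratic in $\psi$, so they are smooth on all of $M$ and $|\nabla X_a|\lesssim|\nabla\psi|$. Define $\Gamma$ by $g(\nabla_{E_c}E_a,E_b)=\epsilon_{abd}\Gamma_{cd}$. In a spin frame over $(E_a)$, the spinor $\psi$ is the real number $|\psi|$. Hence
\begin{equation}\label{dpsi}
\nabla_{E_c}\psi=\psi\left(E_c\log|\psi|+\tfrac12\Gamma_{cd}\ii_d\right).
\end{equation}
The equation $D\psi=0$ and the identity \eqref{witten} now yield
\begin{equation}\label{gauge}
\tr\Gamma=0,\qquad\epsilon_{abc}\Gamma_{ab}=-2E_c\log|\psi|,\qquad\int_M|\psi|^2\left(|\Gamma|^2+R\right)\le16\pi m .
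\end{equation}

\subsection{Harmonic coordinates}
We use \cite[Theorem 1.2 and Section 3.2]{BKKS}. The chosen end lies in a one-ended exterior region $M_{ext}$ with compact, possibly empty, minimal boundary. There are harmonic functions $u^1,u^2,u^3$ on $M_{ext}$, satisfying the Neumann condition and asymptotic to the coordinate functions, and
\begin{equation}\label{bkks}
\int_{M_{ext}}\frac{|\nabla^2u^a|^2}{|\nabla u^a|}\le16\pi m\qquad(a=1,2,3).
\end{equation}
The map $u=(u^1,u^2,u^3)$ is proper, and near infinity it is an asymptotically flat chart with $\nabla u^a-\partial_a\to0$.

\subsection{Transverse traceless tensors}
For a matrix field $p$ on $\R^3$, put $(\dv p)_c=\partial_ap_{ac}$ and $(\curl p)_{cd}=\epsilon_{dab}\partial_ap_{bc}$. The Fourier transform shows that $\curl$ maps the TT tensors in $\dot H^1$ isometrically onto the TT tensors in $L^2$, and that $\curl^2=-\Delta$ on TT tensors. Let $\Pi$ be the $L^2$ projection of matrix fields onto TT tensors.

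We call a field on $\R^3$ \emph{negligible} if its $L^{3/2,\infty}$ norm is $\lesssim m$. By Calder\'on-Zygmund theory and interpolation, smooth Fourier multipliers of degree zero preserve negligible fields. Also, if $f\in\dot H^1$, then $|f|\lesssim|x|^{-2}*|\nabla f|$, and so
\begin{equation}\label{sob}
\|f\|_{L^{3,\infty}}\lesssim\|\nabla f\|_{L^{3/2,\infty}} .
\end{equation}
The gradient part of a vector field $v\in L^2$ is $\nabla\Delta^{-1}\dv v$.

\begin{lemma}\label{CZ}
\textup{(a)} If $v\in L^2$ and $\dv v=f+\dv v'$, where $\|f\|_{L^1}\lesssim m$ and $v'$ is negligible, then the gradient part of $v$ is negligible.

\textup{(b)} If the trace, the skew part, and the gradient parts of the rows of a matrix field $A\in L^2$ are negligible, then so is $A-\Pi A$.
\end{lemma}

\textbf{Proof}: The field $\frac{x}{4\pi|x|^3}*f+\nabla\Delta^{-1}\dv v'$ is negligible. It differs from the gradient part of $v$ by a harmonic field in $L^2+L^{3/2,\infty}$, which must vanish. This proves (a). At a unit frequency $\theta$, the symbol of $\Pi$ projects onto the kernel of $A\mapsto(\tr A,\,A-A^T,\,A\theta\otimes\theta)$. This map has constant rank, so the symbol of $1-\Pi$ factors through it, smoothly in $\theta$. This proves (b). \qed

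\subsection{Maximal foliations}\label{fol}
Let $\g$ be admissible, and put $K=Nk$. Then $\partial_tg_t=2K$, and the volume form does not depend on $t$. The Gauss equation reads $R=|k|^2+2\,\mathbf{Ein}(n,n)$, where $\mathbf{Ein}$ is the Einstein tensor. By the dominant energy condition, $\mathbf{Ein}(n,n)$ bounds every component of $\mathbf{Ein}$ in an orthonormal frame $n,e_1,e_2,e_3$. In particular $\mathbf{Ric}(n,n)\le2\,\mathbf{Ein}(n,n)$. Together with the lapse and Codazzi equations, this gives
\begin{equation}\label{lapse}
\Delta N=qN,\qquad|k|^2\le q\le R,\qquad|\dv k|+|\mathbf{Ric}|\lesssim R,
\end{equation}
where $q=|k|^2+\mathbf{Ric}(n,n)$.

The spacetime spinor bundle is $S\oplus S$, with its positive definite norm. A spatial vector $v$ and the normal $n$ act by
\[
v\cdot(\xi_1,\xi_2)=(v\cdot\xi_1,-v\cdot\xi_2),\qquad n\cdot(\xi_1,\xi_2)=(\xi_2,\xi_1).
\]
A dot will denote the time derivative which acts on spatial vectors by $\dot Y=\partial_tY+K(Y)$, and also its lift to spinors. The corresponding parallel transport identifies the $L^2$ spinors of all slices isometrically. The spacetime connection is
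\[
\hn_Y=\nabla_Y+\tfrac12k(Y)\cdot n\cdot{},\qquad\hn_{\partial_t}\xi=\dot\xi+\tfrac12\nabla N\cdot n\cdot\xi .
\]
On $S\oplus S$ we again write $D=e_j\cdot\nabla_j$, and we put $H=n\cdot D$. This operator is skew-adjoint on $L^2$, its domain is the Sobolev space $H^1$, and its square is $-D^2$. Since $\tr k=0$, the spacetime Dirac operator satisfies
\begin{equation}\label{Dhat}
Nn\cdot\widehat D=-\hn_{\partial_t}+NH .
\end{equation}

For a symmetric tensor $A$, let $D_A=A(e_j)\cdot\nabla_j+\frac12(\dv A)\cdot{}$, which is the formally self-adjoint part of $A(e_j)\cdot\nabla_j$. Because $\tr K=0$, the variation formula of Bourguignon-Gauduchon \cite{BG,BGM} becomes
\begin{equation}\label{Ddot}
\dot D=-D_K .
\end{equation}
By the falloff in Definition \ref{adm}, $D$ is $C^1$ in $t$ as an operator from $H^1$ or $\dot H^1$ to $L^2$. Thus the resolvent
\[
G=(1+H)^{-1}:L^2\to H^1
\]
is $C^1$ in $t$. The Witten spinor of $g_t$ is $\psi_\infty-D^{-1}(D\psi_\infty)$ for a fixed asymptotically constant $\psi_\infty$. So it too is $C^1$ in $t$, with $\dot\psi\in\dot H^1\subset L^6$. By elliptic regularity, all its spatial derivatives are locally $C^1$ in $t$.

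\section{Sobolev Estimates for the Witten Frame}\label{sec3}

In this section $(M,g)$ is as in Theorem \ref{static}. We first construct the chart. The following is a variant of the construction in \cite[Section 3]{DS} which also supplies a cutoff function of small energy. Fix a small universal constant $c_0>0$.

\begin{lemma}\label{chart}
There is an open set $V\subset M_{ext}$, embedded in $\R^3$ by $u$, on which $w+\sum_a|\nabla u^a-X_a|<c_0$. There is a Lipschitz function $\zeta:V\to[0,1]$, with support closed in both $M$ and $\R^3$, whose extension by zero satisfies
\[
\|\nabla\zeta\|^2\lesssim m,\qquad|\{x\in\R^3:\zeta(x)<1\}|\lesssim m^3 .
\]
Moreover, $\zeta=1$ on a smooth domain $\Omega\subset\R^3$ which has compact complement and satisfies \eqref{domain}.
\end{lemma}

\textbf{Proof}: Let $f=w+\sum_a|\nabla u^a-X_a|$ and $U=\{f<c_0\}\subset M_{ext}$. Then $f\to0$ at infinity. On $U$ we have $|\nabla u^a-E_a|<c_0$, so $du$ is nearly an isometry. In particular $U$ misses $\partial M_{ext}$, where the three gradients are linearly dependent. By \eqref{witten} and \eqref{bkks},
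\[
\int_U|\nabla f|^2\lesssim\int_U|\nabla\psi|^2+|\nabla^2u|^2\lesssim m .
\]
Put $\chi=\min\{1,(2-4f/c_0)_+\}$, and for $y\in\R^3$ define
\[
F(y)=\Big(\sum_{u(x)=y}\chi(x)^2\Big)^{1/2}.
\]
The map $u$ is proper and is a local diffeomorphism near the support of $\chi$. So, locally, $F$ is the norm of a finite vector of Lipschitz functions. The area formula gives $\|\nabla F\|^2\lesssim m$, and $F=1$ outside a compact set. Now set
\[
\rho=\frac{(\sqrt2\,\chi-F\circ u)_+}{\sqrt2-1}\le\chi,\qquad V=\{\rho>0\}.
\]
At most one point of a fiber of $u$ can satisfy $2\chi^2>F^2$. Therefore $u$ embeds $V$, and we identify $V$ with its image.

The extension of $\rho$ by zero to $\R^3$ is the maximum of $\rho$ over each fiber, so it is Lipschitz. It equals $1$ outside a compact set, and $\|\nabla\rho\|^2\lesssim m$. The Sobolev inequality for $1-\rho$ shows that $|\{\rho\le0.8\}|\lesssim m^3$. We take $\zeta=\min\{1,(4\rho-1)_+\}$.

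Finally, let $\tilde\rho$ be a mollification of $\rho$ with $|\tilde\rho-\rho|<0.1$. By the coarea formula,
\[
\int_{0.6}^{0.7}|\{\tilde\rho=s\}|\,ds\le\|\nabla\tilde\rho\|\,|\{\rho\le0.8\}|^{1/2}\lesssim m^2 .
\]
Choose a regular value $s\in(0.6,0.7)$ whose level set has area $\lesssim m^2$, and let $\Omega$ be the unbounded component of $\{\tilde\rho>s\}$. The isoperimetric inequality bounds the volume of its complement. \qed

\medskip
From now on $\partial_a$ and $\det g$ refer to the coordinates $u$. On $V$, write $E_a=(\delta_{ab}+P_{ab})\partial_b$, so that $P_{ab}=E_au^b-\delta_{ab}$ and
\begin{equation}\label{ginv}
g^{-1}=(I+P)^T(I+P).
\end{equation}
All errors will be measured by two functions on $\R^3$,
\[
\Lambda=|\nabla\zeta|+1_V\left(|\nabla\psi|+|\nabla^2u|\right),\qquad\Theta=1_V(|P|+w)+1_{\{\zeta<1\}} .
\]
On $V$ we have $|\partial P|+|\partial w|+|\Gamma|\lesssim\Lambda$. The Sobolev inequality for $\zeta P$ and $\zeta w$, which vanish at infinity, and Lemma \ref{chart} give
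\begin{equation}\label{LT}
\|\Lambda\|+\|\Theta\|_{L^6}\lesssim\sqrt m .
\end{equation}
Thus $\Lambda\Theta$ is negligible, by H\"older's inequality. Define
\[
p=\zeta P,\qquad\tilde\Gamma=\zeta|\psi|(\det g)^{1/4}\,\Gamma=\zeta\Gamma+O(\Lambda\Theta).
\]

\begin{prop}\label{frame}
The fields $\nabla(\zeta w)$, $\zeta\nabla w$, $\dv p$, $\curl p+\tilde\Gamma$, and $\tilde\Gamma-\Pi\tilde\Gamma$ are negligible.
\end{prop}

\textbf{Proof}: The Euclidean gradient of $\zeta w$ differs by $O(\Lambda\Theta)$ from $\zeta\sqrt{\det g}\,g^{ab}\partial_bw$. The divergence of the latter is $\zeta\sqrt{\det g}\,\Delta_gw+O(\Lambda^2)$, which has $L^1$ norm $\lesssim m$ by \eqref{witten} and \eqref{w}. Lemma \ref{CZ}(a) shows that $\nabla(\zeta w)$ is negligible, and hence so is $\zeta\nabla w$. By \eqref{gauge}, $\tilde\Gamma$ is traceless and its skew part is negligible.

Next, we have
\[
E_aP_{bc}=\nabla^2u^c(E_a,E_b)+g(\nabla_{E_a}E_b,\nabla u^c).
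\]
Since $\nabla u^c=E_c+O(|P|)$, it follows that
\[
\partial_ap_{bc}=\zeta\,\nabla^2u^c(E_a,E_b)+\epsilon_{bcd}\tilde\Gamma_{ad}+O(\Lambda\Theta).
\]
The Hessian is symmetric and traceless. Taking the trace and the skew part in $a,b$, we obtain
\[
(\dv p)_c=\epsilon_{acd}\tilde\Gamma_{ad}+O(\Lambda\Theta),\qquad\curl p=-\tilde\Gamma+O(\Lambda\Theta).
\]
This proves the third and fourth claims. The rows of $\curl p$ are divergence free, so the rows of $\tilde\Gamma$ have negligible gradient parts. Lemma \ref{CZ}(b) gives the last claim. \qed

\medskip
For the initial slice of an admissible spacetime, we also define
\[
\kappa_{cd}=\zeta|\psi|(\det g)^{1/4}\,k(E_c,E_d).
\]
By \eqref{gauge} and \eqref{lapse},
\begin{equation}\label{total}
\|\tilde\Gamma\|^2+\|\kappa\|^2\le16\pi m .
\end{equation}

\begin{lemma}\label{kappa}
The field $\kappa-\Pi\kappa$ is negligible.
\end{lemma}

\textbf{Proof}: The matrix $\kappa$ is symmetric and traceless, and $\int_V|k|^2\le\int_VR\lesssim m$. Its $c$-th row differs from the vector field $\zeta\sqrt{\det g}\,k(E_c)$ by $O(1_V\Theta|k|)$, which is negligible. By \eqref{lapse}, the Euclidean divergence of this vector field is $O(1_V(R+\Lambda|k|))$, which has $L^1$ norm $\lesssim m$. Now apply both parts of Lemma \ref{CZ}. \qed

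\section{Weighted Estimates for $\dot\psi$ and the Resolvent}\label{sec4}

Let $\g$ be admissible. The estimates of this section hold on the whole of each slice, including the part hidden behind horizons, and use no coordinates. Define
\[
W=w+1-N^2,\qquad e=-\Delta W=2|\nabla\psi|^2+\tfrac12R|\psi|^2+2|\nabla N|^2+2qN^2 .
\]
By \eqref{lapse}, we have $|K|^2+|\psi|^2|k|^2\lesssim e$. Fix $\alpha\in(0,1)$.

\begin{lemma}\label{Nlem}
We have $|\psi|^4\le N\le1$, and therefore $1-N\le2w$ and $w\le W\le\min\{5w,2\}$. Moreover,
\[
\int_Me\lesssim m,\qquad\|W^{-\alpha/2}N\nabla N\|\lesssim\sqrt m .
\]
\end{lemma}

\textbf{Proof}: By \eqref{w}, $\Delta|\psi|^4\ge R|\psi|^4\ge q|\psi|^4$. Both $N$ and $|\psi|$ tend to $1$ at infinity, so the pointwise bounds follow from the maximum principle. Testing $\Delta N=qN$ against compactly supported truncations of $N-|\psi|$, and applying Cauchy-Schwarz, we get
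\[
\int_M|\nabla N|^2+qN^2\le\int_M|\nabla\psi|^2+q|\psi|^2\le16\pi m .
\]
This bounds $\int e$. The function $v=1-N^2$ satisfies $0\le v\le W$ and $0\le-\Delta v\le e$. Testing against $(v^{1-\alpha}-\varepsilon)_+$ and letting $\varepsilon\to0$ gives $(1-\alpha)\int W^{-\alpha}|\nabla v|^2\le\int e$. \qed

\medskip
For a section $\xi$ of $S\oplus S$, put
\[
[\xi]=\|W^{\alpha/2}\nabla\xi\|+\|\sqrt e\,\xi\| .
\]
The next lemma is the key estimate. It combines the Lichnerowicz formula with the classical Hardy inequality attached to a positive superharmonic function. It says that a source placed where $W$ is small produces a spinor which is small, in the mean, wherever the field is strong.

\begin{lemma}\label{hardy}
For all $\lambda\in\R$ and $\xi\in H^1$, we have $[\xi]\lesssim\|W^{\alpha/2}(\lambda+H)\xi\|$.
\end{lemma}

\textbf{Proof}: By density we may take $\xi\in C_c^\infty$. Let $f=(\lambda+H)\xi$ and $\omega=W^\alpha$. Pair the identity $(\lambda^2+D^2)\xi=(\lambda-H)f$ with $\omega\xi$. Since $R\ge0$ and $(\lambda+H)(\omega\xi)=\omega f+n\cdot\nabla\omega\cdot\xi$, we find
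\[
\int_M\omega|\nabla\xi|^2-\tfrac12(\Delta\omega)|\xi|^2\le\int_M\omega|f|^2+|\nabla\omega||\xi||f| .
\]
On the other hand,
\[
-\Delta\omega=\alpha W^{\alpha-1}e+\frac{1-\alpha}\alpha\,\frac{|\nabla\omega|^2}\omega .
\]
The second term absorbs $|\nabla\omega||\xi||f|$, by Young's inequality. The first is at least $\frac\alpha2e$, since $W\le2$. \qed

\begin{lemma}\label{bilinear}
If $\xi\in C_c^\infty$ and $\xi'\in H^1_{loc}$, or if $\xi,\xi'\in H^1$, then
\[
|(\dot D\xi,\xi')|\lesssim[\xi]\left(\|\nabla\xi'\|+\|\sqrt e\,\xi'\|\right).
\]
\end{lemma}

\textbf{Proof}: The second case follows from the first by density. By \eqref{Ddot}, $-\dot D=D_{wK}+D_{|\psi|^2K}$. The description of $D_A$ as a self-adjoint part gives
\[
|(D_{wK}\xi,\xi')|\lesssim\int_Mw|K|\left(|\nabla\xi||\xi'|+|\xi||\nabla\xi'|\right).
\]
This is bounded as required, because $w\le W^{\alpha/2}$ and $|K|\lesssim\sqrt e$. For the other term we move the whole operator onto $\xi'$. By \eqref{lapse},
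\[
|\dv(|\psi|^2K)|\lesssim|\nabla\psi||K|+|\psi||k||\nabla N|+|\psi|^2R\lesssim e .
\]
Hence $|(\xi,D_{|\psi|^2K}\xi')|\lesssim\int\sqrt e\,|\xi||\nabla\xi'|+e|\xi||\xi'|$. \qed

\begin{prop}\label{time}
We have $\|W^{-\alpha/2}\dot\psi\|\lesssim\sqrt m$, and in particular $\|\dot\psi\|\lesssim\sqrt m$. For every $f\in L^2$,
\[
[Gf]+\|\dot Gf\|\lesssim\|W^{\alpha/2}f\| .
\]
\end{prop}

\textbf{Proof}: Let $\Psi=(\psi,0)\in S\oplus S$. Then $D\dot\Psi=-\dot D\Psi$. For $\xi\in C_c^\infty$, the three preceding lemmas, with $\lambda=0$, give
\[
|(\dot\Psi,D\xi)|=|(\dot D\xi,\Psi)|\lesssim\sqrt m\,[\xi]\lesssim\sqrt m\,\|W^{\alpha/2}D\xi\| .
\]
By the Riesz representation theorem, there is a spinor $\sigma$ with $\|W^{-\alpha/2}\sigma\|\lesssim\sqrt m$ and $D(\dot\Psi-\sigma)=0$. The harmonic spinor $\dot\Psi-\sigma$ lies in $L^6+L^2$, so it tends to zero at infinity by interior estimates. Its squared norm is subharmonic, and thus $\dot\Psi=\sigma$.

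The bound on $[Gf]$ is Lemma \ref{hardy} with $\lambda=1$. Given $f'\in L^2$, let $\xi'=G^*f'=(1-H)^{-1}f'$. Then $\|\nabla\xi'\|\le\|D\xi'\|\le\|f'\|$, and Lemma \ref{hardy} with $\lambda=-1$ gives $\|\sqrt e\,\xi'\|\lesssim\|f'\|$. Since $\dot G=-G\dot HG$, Lemma \ref{bilinear} yields
\[
|(\dot Gf,f')|=|(\dot DGf,n\cdot\xi')|\lesssim[Gf]\,\|f'\| .\qed
\]

We now introduce the fields which carry the wave. For $c=1,2,3$, let
\[
Y_c=|\psi|^2X_c,\qquad Z_c=\hn_{Y_c}\Psi .
\]
The power of $|\psi|$ is chosen so that $|Y_c|=|\psi|^4\le N$. Where $\psi\ne0$, formula \eqref{dpsi} gives
\begin{equation}\label{Z}
Z_c=|\psi|^4\,\psi\left(E_c\log|\psi|+\tfrac12\Gamma_{cd}\ii_d,\ -\tfrac12k(E_c,E_d)\ii_d\right).
\end{equation}
Here and below, $\psi\varphi=(\psi\varphi_1,\psi\varphi_2)$ for $\varphi\in\HH^2$. By \eqref{witten}, at every time
\begin{equation}\label{Znorm}
\sum_c\|Z_c\|^2\le\int_M|\nabla\psi|^2+\tfrac14|k|^2|\psi|^2\le4\pi m .
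\end{equation}

\begin{prop}\label{evolution}
Let $Z=Z_c$ and $\xi\in C^1([0,t];H^1)$. Then
\[
\left|(Z,\xi)\Big|_0^t-\int_0^t(Z,\dot\xi-H\xi)\,ds\right|\lesssim\sqrt m\int_0^t[\xi]\,ds .
\]
\end{prop}

\textbf{Proof}: Write $Y=Y_c$ and $\beta=\hn_{\partial_t}\Psi=\dot\Psi+\frac12\nabla N\cdot n\cdot\Psi$. By \eqref{Dhat}, $\widehat D\Psi=-N^{-1}n\cdot\beta$. The Ricci identity for spinors gives
\[
\widehat DZ=\hn_Y\widehat D\Psi-n\cdot\hn_{\hn_nY}\Psi+e_j\cdot\hn_{\hn_jY}\Psi+\tfrac12\mathbf{Ric}(Y)\cdot\Psi .
\]
Multiply by $Nn$. The left side becomes $-\dot Z+NHZ+O(e)$. The first term on the right becomes
\[
-\hn_Y\beta+N^{-1}(YN)\beta-n\cdot k(Y)\cdot\beta=-\nabla_Y\beta+O(\sqrt e\,|\beta|),
\]
since $|Y|\le\min\{N,|\psi|\}$. For the next two terms we use
\[
N\hn_nY=\dot Y+(YN)n,\qquad\hn_jY=\nabla_jY+k(e_j,Y)n,\qquad\hn_n\Psi=N^{-1}\beta,
\]
together with $|\dot Y|\lesssim|\dot\psi|$, $|\nabla Y|+|\hn_j\Psi|\lesssim\sqrt e$, and the same bound on $|Y|$. These terms are then $O(e+\sqrt e\,|\dot\psi|)$. The last term is $O(R|\psi|^2)$, by \eqref{lapse}. Altogether,
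\[
\dot Z=NHZ+\nabla_Y\beta+Q,\qquad|Q|\lesssim\sqrt e\,(\sqrt e+|\dot\psi|).
\]

By a cutoff argument, it suffices to treat compactly supported $\xi$. Integrating by parts, we get
\begin{align*}
\frac d{ds}(Z,\xi)-(Z,\dot\xi-H\xi)={}&\big(Z,(1-N)H\xi-n\cdot\nabla N\cdot\xi\big)+(Q,\xi)\\
&-\big(\beta,(\dv Y)\xi\big)-(\beta,\nabla_Y\xi).
\end{align*}
The first three terms on the right are $O(\sqrt m\,[\xi])$, by Lemma \ref{Nlem}, Proposition \ref{time}, and \eqref{Znorm}. Since $|Y|\le N$, the last is bounded by
\[
\left(\|W^{-\alpha/2}\dot\psi\|+\|W^{-\alpha/2}N\nabla N\|\right)\|W^{\alpha/2}\nabla\xi\|\lesssim\sqrt m\,[\xi].\qed
\]

\section{Proofs of the Theorems}

\subsection{Proof of Theorem \ref{static}}
Take $\Omega$ from Lemma \ref{chart}, and let $h\in\dot H^1$ be the TT tensor with
\[
\curl h=2\,\Pi\tilde\Gamma .
\]
By \eqref{gauge}, $\|\nabla h\|^2\le4\|\tilde\Gamma\|^2\le64\pi m$, which is \eqref{energy}.

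By Proposition \ref{frame}, the divergence and curl of $2p+h$ are negligible. Its full gradient is obtained from these by multipliers of degree zero, so it is negligible too. Then \eqref{sob} gives $\|2p+h\|_{L^{3,\infty}}\lesssim m$. On $\Omega$ we have $p=P$, and \eqref{ginv} shows that
\[
g-\delta-h=-(p+p^T+h)+O(\Theta^2),\qquad\partial(g-\delta-h)=-\partial(p+p^T+h)+O(\Lambda\Theta).
\]
Since $p+p^T+h$ is the symmetric part of $2p+h$, the estimate \eqref{remainder} follows from \eqref{LT}. \qed

\subsection{Proof of Theorem \ref{dynamic}}
The objects of Section \ref{sec3} will always refer to the initial slice. Let $h$ be the linear wave with
\[
\curl h(0)=2\,\Pi\tilde\Gamma,\qquad\partial_th(0)=2\,\Pi\kappa .
\]
By \eqref{total}, $\mathcal E(h)\le m$. Define
\[
\ell(x)=\int_0^t\left(|\dot\psi|+|K|\right)(s,x)\,ds,\qquad\Omega_t=\{x\in\Omega:\ell(x)\le c_0\}.
\]
Lemma \ref{Nlem} and Proposition \ref{time}, with $\alpha=\frac12$, give $\|\ell\|\lesssim t\sqrt m$. Hence $|\R^3\setminus\Omega_t|\lesssim m^3+mt^2$.

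All of our estimates so far are invariant under scaling and translation. We may thus assume that $L=1$ and $x_0=0$, so that $m,t\le1$. Write $B_r=B(0,r)$, and choose $\alpha=2-1/\gamma$.

\medskip
\emph{Step 1: the weight stays small on $B_3$.} Let $y(s)=\int_{B_3}\zeta^2w(s)$. Proposition \ref{frame} and \eqref{sob} give $y(0)\lesssim m$. By Proposition \ref{time}, H\"older's inequality, and $W\le5w$,
\[
|y'|\lesssim\int_{B_3}\zeta^2|\dot\psi|\lesssim\sqrt m\left(\int_{B_3}\zeta^2W^\alpha\right)^{1/2}\lesssim\sqrt m\,y^{\alpha/2}.
\]
Thus $y^{1-\alpha/2}\lesssim\sqrt m$ on $[0,t]$. Since $\gamma=1/(2-\alpha)$, we conclude that
\begin{equation}\label{Wsmall}
\int_{B_3}\zeta^2W\lesssim m^\gamma,\qquad\int_{B_3}\zeta^2W^\alpha\lesssim m^{2\gamma-1}.
\end{equation}

\medskip
\emph{Step 2: freezing the resolvent.} For bounded $\varphi:\R^3\to\HH^2$ supported in $B_3$, let $J\varphi=\zeta\psi_0\varphi$, where $\psi_0$ is the initial Witten spinor. The map $J$ does not depend on time. Its adjoint is
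\[
J^*\xi=\zeta\sqrt{\det g_0}\;\overline{\psi_0}\,\xi,
\]
where the quaternionic product may be computed in any spin frame. Proposition \ref{time} and \eqref{Wsmall} give, for $s\le t$,
\[
[G_sJ\varphi]+\|\dot G_sJ\varphi\|+\|(G_s-G_0)J\varphi\|\lesssim m^{\gamma-1/2}\sup|\varphi| .
\]
Now let $\varphi$ be $C^1$ in time, and apply Proposition \ref{evolution} to $\xi=G_sJ\varphi(s)$, for which $H\xi=J\varphi-\xi$. Using \eqref{Znorm} to drop the term with $\dot G$ and to replace $G_s$ by $G_0$, we obtain
\begin{equation}\label{frozen}
(Z_c,G_0J\varphi)\Big|_0^t=\int_0^t\big(Z_c,G_0J(\dot\varphi+\varphi)-J\varphi\big)\,ds+O\big(m^\gamma\sup(|\varphi|+|\dot\varphi|)\big).
\end{equation}
The operators in this formula involve only the initial slice.

\medskip
\emph{Step 3: comparison with the linear wave.} The Euclidean version of $H$ is
\[
H_\flat(\varphi_1,\varphi_2)=(-\ii_a\partial_a\varphi_2,\ \ii_a\partial_a\varphi_1).
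\]
On fields of imaginary quaternions, $\ii_a\partial_a=-\dv+\curl$. Therefore
\[
z_c=\tfrac14\big((\curl h)_{cd}\ii_d,\ -\partial_th_{cd}\ii_d\big)
\]
solves $\dot z_c=H_\flat z_c$. Put $F_c=J^*Z_c-z_c$. By \eqref{Z}, Proposition \ref{frame}, and Lemma \ref{kappa}, the field $F_c(0)$ is negligible. In particular $\|F_c(0)\|_{L^1(B_3)}\lesssim m$.

Since $D\psi_0=0$ and $E_a\cdot\psi_0=\psi_0\ii_a$, at time zero we have
\[
|HJ\varphi-JH_\flat\varphi|\lesssim|\nabla\zeta||\varphi|+\zeta|P||\partial\varphi| .
\]
By \eqref{LT}, it follows that $\|G_0J(1+H_\flat)\varphi-J\varphi\|\lesssim\sqrt m\,\|\varphi\|_{C^1}$. We now apply \eqref{frozen} to $(1+H_\flat)\varphi$, for smooth $\varphi$, and subtract the weak form of the equation for $z_c$. The result is
\begin{equation}\label{compare}
\left|(F_c(t),\varphi(t))-\int_0^t(F_c,\dot\varphi-H_\flat\varphi)\,ds\right|\lesssim m^\gamma\sup_s\left(\|\varphi\|_{C^1}+\|\dot\varphi\|_{C^1}\right).
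\end{equation}

Let $I_c$ be the second component of $\int_0^tF_c\,ds$. Given $f\in C_c^\infty(B_2;\HH)$, solve $\dot\varphi-H_\flat\varphi=(0,f)$ with $\varphi(t)=0$. By finite speed of propagation, $\varphi$ is supported in $B_3$. The field $\dot\varphi$ solves the homogeneous equation, so $\|\varphi\|_{H^3}\le\|\dot\varphi\|_{H^3}=\|f\|_{H^3}$. As $H^3\subset C^1$, the estimate \eqref{compare} gives
\begin{equation}\label{Iweak}
|(I_c,f)|\lesssim m^\gamma\|f\|_{H^3}.
\end{equation}

\medskip
\emph{Step 4: high frequencies.} Use \eqref{frozen} once more, now for all bounded measurable $\varphi$ supported in $B_3$ and independent of time. By duality,
\[
\Big\|\int_0^tJ^*Z_c\,ds-J^*\Xi\Big\|_{L^1(B_3)}\lesssim m^\gamma,\qquad\Xi=G_0^*\Big(Z_c(0)-Z_c(t)+\int_0^tZ_c\,ds\Big).
\]
By \eqref{Znorm}, the $H^1$ norm of $\Xi$ on the initial slice is $\lesssim\sqrt m$. Since
\[
|\partial(J^*\Xi)|\lesssim1_V(|\nabla\Xi|+\Lambda|\Xi|),
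\]
we get $\|\partial(J^*\Xi)\|_{L^1(B_3)}\lesssim\sqrt m$. The second component of $\int_0^tz_c\,ds$ is $-\frac14(h(t)-h(0))_{cd}\ii_d$, and its gradient obeys the same bound. So, in $L^1(B_3)$, the field $I_c$ is the sum of a term with gradient $O(\sqrt m)$ and a term of size $O(m^\gamma)$.

Let $\phi_r$ be a standard mollifier at scale $r\le1$. The decomposition just obtained bounds $I_c-I_c*\phi_r$, and \eqref{Iweak} bounds $I_c*\phi_r$ by duality. Thus
\[
\|I_c\|_{L^1(B_1)}\lesssim r\sqrt m+m^\gamma+m^\gamma r^{-3}.
\]
Taking $\gamma=\frac9{10}$ and $r=m^{1/10}$, we arrive at
\begin{equation}\label{Istrong}
\|I_c\|_{L^1(B_1)}\lesssim m^{3/5}.
\end{equation}

\medskip
\emph{Step 5: recovering the metric.} Consider a point of $\Omega_t$ and a time $s\le t$. There $|\psi_s-\psi_0|\le\ell\le c_0$. So $|\psi_s|$ and $N\ge|\psi_s|^4$ are bounded below, and each of $|\psi_s|$, $N$, $\overline{\psi_0}\psi_s$, and $\det g_0$ is $1+O(\Theta+\ell)$. Also $g_s=g_0+O(\ell)$. From $\partial_sE_c=\dot E_c-K(E_c)$ and $|\dot E_c|\lesssim|\dot\psi|$, we get $E_c(s)=\partial_c+O(\Theta+\ell)$. By \eqref{Z}, the second component of $J^*Z_c(s)$ is therefore
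\begin{equation}\label{second}
-\tfrac12K_{cd}\ii_d+O\big((\Theta+\ell)|K|\big),
\end{equation}
where $K_{cd}=\frac12\partial_sg_{cd}$ are coordinate components. Integrating in $s$ gives
\[
-4I_c=\big(g_t-g_0-h(t)+h(0)\big)_{cd}\ii_d+O\big((\Theta+\ell)\ell\big)\quad\text{on }\Omega_t .
\]
The last term is $O(m)$ in $L^1(\Omega_t\cap B_1)$. So is $g_0-\delta-h(0)$, by Theorem \ref{static}. The set $B_1\setminus\Omega_t$ has measure $\lesssim m$ and $\|I_c\|\lesssim\sqrt m$, so $I_c$ is $O(m)$ in $L^1(B_1\setminus\Omega_t)$. Hence
\[
\big\|1_{\Omega_t}(g_t-\delta-h(t))_{cd}\ii_d+4I_c\big\|_{L^1(B_1)}\lesssim m .
\]
For the spatial components, \eqref{strong} and \eqref{weak} now follow from \eqref{Istrong} and \eqref{Iweak}. The only other nonzero component of $\g-\eta-h$ is $1-N^2$. It lies between $0$ and $W$, and so is controlled by \eqref{Wsmall}. \qed

\subsection{Proof of Corollary \ref{limit}}
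The waves $m_i^{-1/2}h_i$ have energy at most $1$. Along a subsequence, their initial data converge weakly in $\dot H^1\times L^2$ to those of a linear wave $h_\infty$ with $\mathcal E(h_\infty)\le1$. The same weak convergence then holds at every time, and $m_i^{-1/2}h_i(t)\to h_\infty(t)$ in $L^2_{loc}$ by Rellich's theorem. The first claim follows from \eqref{strong} and $|\R^3\setminus\Omega_{i,t}|\to0$.

Suppose that $\mathcal E(h_\infty)=1$, and let $z_c^\infty$ be built from $h_\infty$ as in Step 3. Then $\sum_c\|z_c^\infty(t)\|^2=4\pi$. Dropping the index $i$, put
\[
\tilde z_c=m^{-1/2}(\det g_0)^{-1/4}J^*Z_c(t).
\]
Apply \eqref{compare}, at a large fixed scale, to solutions of $\dot\varphi=H_\flat\varphi$ with $\varphi(t)\in C_c^\infty$. This shows that $m^{-1/2}F_c(t)\rightharpoonup0$. Since $\det g_0=1+O(\Theta)$, we get $\tilde z_c\rightharpoonup z_c^\infty(t)$ in $L^2$. But $\sum_c\|\tilde z_c\|^2\le4\pi$ by \eqref{Znorm}, so the convergence is strong.

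On $\Omega_t$ we have $m^{-1/2}|k|\lesssim\sum_c|\tilde z_c|$. By \eqref{second}, the second component of $\tilde z_c$ differs there from $-\frac12m^{-1/2}k_{cd}\ii_d$ by $O((\Theta+\ell)\sum_c|\tilde z_c|)$. The factor $1_{\Omega_t}(\Theta+\ell)$ is bounded and tends to zero in measure, so this error tends to zero in $L^2$. The second claim follows. \qed

\appendix
\section{Examples}

We recall two known families, which illustrate the two terms in Theorem \ref{static}. Neither is used in the proofs.

\subsection{Weak waves}
Let $h$ be a smooth, compactly supported TT tensor. For small $\varepsilon$, the metric $\delta+\varepsilon h$ is conformal to an asymptotically flat metric $\delta+\varepsilon h+O(\varepsilon^2)$ with $R=0$. By the second variation formula of Brill-Deser \cite{BD}, its mass is
\[
m=\frac{\varepsilon^2}{64\pi}\int_{\R^3}|\nabla h|^2+O(\varepsilon^3),
\]
with constants depending on $h$. Thus deviations of order $\sqrt m$ do occur, and the constant in \eqref{energy} is exactly the one given by perturbation theory.

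\subsection{A small black hole}
The Schwarzschild spacetime has a reflection symmetric maximal foliation which exists for all $t\ge0$ \cite{E}. Dividing by the composition of the reflection with the antipodal map gives an admissible spacetime whose slices are $\mathbb{RP}^3$ minus a point. Its curvature reaches order $m^{-2}$, so it is not a small perturbation of Minkowski space, yet Theorem \ref{dynamic} applies for every $T$. At large distances, $g_0-\delta$ and $1-N^2$ are of order $m/r$. This matches the norms in \eqref{remainder} and the limiting exponent $\gamma=1$ in \eqref{weak}.

\end{document}
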